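\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{The Conley conjecture for projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

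\begin{abstract}
We prove that every Hamiltonian diffeomorphism of a smooth complex projective hypersurface of degree at least three has infinitely many periodic points. The same holds for every complete intersection with an equation of degree at least three. The new cases are the Fano ones, such as cubic surfaces and cubic threefolds. No non-degeneracy is assumed. The proof compares the mean indices of the periodic orbits with the exponents of the quantum connection in large positive characteristic.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper concerns the Conley conjecture on Fano manifolds. Let $M\subset\C P^{n+b}$ be a smooth complete intersection of complex dimension $n\geq1$, cut out by equations of degrees $d_1,\dots,d_b\geq 2$. We equip $M$ with the Fubini--Study form $\omega$, scaled to represent the hyperplane class $h$. Then $c_1(M)=Nh$, where $N=n+b+1-\sum d_i$.

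\begin{thm}[The Conley conjecture]\label{main}
Assume that $d_i\geq3$ for some $i$. Then every Hamiltonian diffeomorphism $\varphi$ of $M$ has infinitely many periodic points. In particular, if each iterate of $\varphi$ has finitely many fixed points, then the periods of the simple periodic orbits are unbounded.
\end{thm}

Projective spaces and quadrics carry Hamiltonian torus actions with isolated fixed points, and a generic element of the torus has finitely many periodic points. So the theorem settles the question for all hypersurfaces.

\begin{cor}
A smooth projective hypersurface of positive dimension admits a Hamiltonian diffeomorphism with finitely many periodic points if and only if its degree is one or two.
\end{cor}

Conley made his conjecture for tori. It was proved for weakly non-degenerate maps of symplectically aspherical manifolds in \cite{SZ}, and without such an assumption for surfaces of positive genus in \cite{FH}, for tori in \cite{Hi} and for aspherical manifolds in \cite{Gi}. Later work covered manifolds with $c_1|_{\pi_2}=0$ \cite{GG1,He1}, negative monotone manifolds \cite{CGG,GG3} and cotangent bundles \cite{He2}. By \cite{GG4}, the conjecture can fail on a closed manifold only if some sphere has both positive area and positive Chern number. Theorem~\ref{main} is therefore known for $N\leq0$.

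To our knowledge, the conjecture had not been established for any Fano manifold. The argument in \cite{He2}, like its predecessors, starts from the fact that an orbit with non-zero mean index leaves every bounded range of degrees under iteration. When $N>0$, recapping brings it back. Chance and McDuff have conjectured that a failure of the Conley conjecture forces some Gromov--Witten invariant to be non-zero; see \cite{GG4}. This prediction does not bear on Theorem~\ref{main}, since Fano complete intersections are rationally connected and have many non-zero invariants.

The closest earlier results concern maps with a prescribed number of fixed points. Shelukhin \cite{Sh1} proved that, when quantum homology is semisimple, a map with more fixed points than the homological minimum has infinitely many periodic points. The quantum homology of the manifolds in Theorem~\ref{main} is not semisimple. For maps that attain the minimum, quantum Steenrod operations give obstructions to having finitely many periodic points; see \cite{CiGG,Sh2,AS,BSWX}. We make no assumption on the number of fixed points.

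The proof uses only the shape of the quantum differential equation of $M$. Let $q$ and $u$ be variables of degrees $2N$ and $2$, and let $*$ be the quantum product.

\begin{definition}\label{hyper}
Let $(M^{2n},\omega)$ be closed and simply connected. Assume that $h=[\omega]$ is a primitive integral class and that $c_1(M)=Nh$ with $N\geq1$. We call $M$ \emph{hypergeometric} if, for some $\kappa\in\Q$ which is zero unless $N=1$, the class $\tilde h=h+\kappa q$ and the connection $\nabla=uq\partial_q+\tilde h\,*$ satisfy the following conditions.
\begin{enumerate}
\item[\textbf{(Q1)}] There are rational numbers $c\neq0$ and $\beta_1,\dots,\beta_s\in(0,1)$, where $s=n+1-N$, such that
\[
\nabla^{n+1}1=c\,q\prod_{i=1}^s(\nabla+\beta_iu)\,1 .
\]
\item[\textbf{(Q2)}] The $\Q[q]$-span of the cup powers $1,h,\dots,h^n$ is preserved by $\tilde h\,*$, and their $\Q$-span has a graded complement in $H^*(M;\Q)$ that is annihilated by $\tilde h\,*$.
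\end{enumerate}
The numbers $\beta_i$ are the \emph{exponents} of $M$.
\end{definition}

\begin{thm}\label{theorem}
Let $M$ be hypergeometric with at least two distinct exponents. Then every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
By the results quoted above, we may assume that $N\geq1$. Then $n\geq 2$, and $M$ is simply connected and contains a line. Put $\kappa=\prod d_i!$ if $N=1$, and $\kappa=0$ otherwise. By Givental's mirror theorem \cite{Giv}, the $J$-function of $M$ is
\[
e^{-\kappa q/u}\sum_{m\geq0}q^{m+h/u}\,
\frac{\prod_{i}\prod_{j=1}^{d_im}(d_ih+ju)}{\prod_{j=1}^m(h+ju)^{n+b+1}} .
\]
This function satisfies the same differential equations as the section $1$ of the quantum connection. Comparing consecutive terms gives (Q1), with $c=\prod d_i^{d_i}$ and with exponents $j/d_i$, $0<j<d_i$. An equation of degree at least three contributes two distinct exponents.

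For (Q2), recall that monodromy preserves the quantum product. Its invariants are spanned by the powers of $h$, and it acts irreducibly on their orthogonal complement, the primitive part of $H^n(M;\Q)$. So $\tilde h\,*$ preserves both parts. If $N\geq2$, it vanishes on the primitive part for degree reasons. If $N=1$, then (Q1) shows that its eigenvalues are $0$ and $cq$. For $n\geq3$ the latter, which corresponds to the spectral radius of $c_1*$, is simple by \cite{Ke}. Hence $\tilde h\,*$ is nilpotent on the primitive part, and it vanishes there by irreducibility. The remaining case is the cubic surface. There $h*\gamma=q\sum_E(\gamma\cdot E)E=-6q\gamma$ for primitive $\gamma$, where $E$ runs over the $27$ lines. Thus Theorem~\ref{theorem} applies.
\end{proof}

\begin{rmk}
The assumption on the exponents cannot be dropped, since $\C P^n$ has no exponents and a quadric of dimension $n\geq3$ has the single exponent $1/2$. A Fano intersection of two or more quadrics has all exponents equal to $1/2$. These are the only complete intersections that we leave undecided.
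\end{rmk}

\subsection{Organization of the paper}
Section~\ref{prelim} fixes conventions, recalls equivariant Floer theory and constructs a connection on it. Section~\ref{proof} contains the proof of Theorem~\ref{theorem} and begins with an outline.

\subsection{Acknowledgments}
The proof owes several ideas to earlier work. The augmented action is due to Ginzburg and G\"urel \cite{GG1}. The use of the equivariant product of \cite{Se1,ShZ} to rule out short bars is Shelukhin's \cite{Sh1}. Our connection is a $\Z/p$ version of Seidel's \cite{Se2}, and its compatibility with the product is modelled on the theorem of Seidel and Wilkins \cite{SW}. The $p$-curvature of the quantum connection was studied in \cite{Le,Ch}, following Katz \cite{Ka}. The way in which the relative position of two sets of exponents enters is reminiscent of the interlacing criterion of \cite{BH}.

\section{Preliminaries}\label{prelim}

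From now on $M$ is hypergeometric. We work over $\F=\F_p$, where $p$ is an odd prime so large that $H^*(M;\Z)$ has no $p$-torsion and that (Q1) and (Q2) hold modulo $p$ with $c\neq0$. Put $\Lambda=\F[q^{\pm1}]$ and $\QH=H^*(M;\F)\otimes\Lambda$. Since $M$ is monotone, generic almost complex structures achieve transversality, and sphere bubbling has codimension two; see \cite{MS}.

\subsection{Periodic orbits and Floer homology}
Let $G$ be a one-periodic Hamiltonian, and let $\bar x$ be a capped one-periodic orbit. We normalize the action $\mathcal A_G$, the Conley--Zehnder index $\mu$ and the mean index $\Delta$ as in \cite{He2}, but we use cohomological notation. Thus we call
\[
a(\bar x)=-\mathcal A_G(\bar x),\qquad |\bar x|=n-\mu(\bar x),\qquad m(\bar x)=-\Delta(\bar x)
\]
the action, the degree and the \emph{mean degree} of $\bar x$. The variable $q$ acts by recapping. It raises the action by $1$, and the degree and mean degree by $2N$. Action and mean degree are homogeneous under iteration.

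For non-degenerate $G$, let $C(G)$ be the Floer complex over $\Lambda$. Its differential has degree one and increases the action. Its homology is identified with $\QH$, and $\QH$ acts on it by the quantum cap product. The pair-of-pants product adds degrees and does not decrease the total action.

An isolated orbit $\bar x$ splits under a small perturbation into orbits with degrees in $[m(\bar x),m(\bar x)+2n]$. The trajectories of small energy between them stay close to $x$ and define the local Floer homology $\HF^{loc}(x)$. If the linearized return map has no root of unity other than $1$ as an eigenvalue, then $\dim\HF^{loc}(x^k)$ is independent of $k$; see \cite[Theorem 1.1]{GG2} and \cite{Sh1}.

Setting $u=0$ in (Q1) gives $\tilde h^s(\tilde h^N-cq)=0$, where the powers are now quantum powers. Hence
\[
e=(\tilde h^N/cq)^s
\]
is an idempotent. By (Q2), $e\QH=\F[\tilde h^{\pm1}]$. This is a graded field, of dimension one in each even degree.

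\begin{lem}\label{field}
There is a constant $K$, independent of $G$, with the following property. If a class $z$ in the homology of $C(G)^{\geq a}$ vanishes in the homology of $C(G)$, then $ez$ vanishes in the homology of $C(G)^{\geq a-K}$.
\end{lem}

\begin{proof}
Let $\bar G$ generate the inverse flow. Since $e$ is the unit of a field summand, the estimate of Entov and Polterovich \cite{EP1,EP2} shows that $e$ is represented by cycles in $C(G)$ and $C(\bar G)$ whose actions add up to at least $-K$. The product of $z$ with the second cycle lies in a filtered piece of $\QH$. This piece injects into $\QH$, so the product is zero. Now multiply by the first cycle and use associativity.
\end{proof}

\subsection{Equivariant Floer homology}\label{equiv}
We follow \cite{Se1,ShZ,Sh1}. Let $\Gamma$ be the group of $p$-th roots of unity, acting on $\C$ and on $S^\infty\subset\C^\infty$. Fix the standard invariant Morse function on $S^\infty$. Its critical orbits correspond to the monomials in $H^*(B\Gamma)=\F[u]\otimes\langle1,\xi\rangle$, where $|\xi|=1$. Let $G^p$ be the $p$-th iterate of $G$, rescaled to period one, and assume that it is non-degenerate. The equivariant complex is
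\[
\cC(G)=C(G^p)\otimes H^*(B\Gamma).
\]
Its differential counts pairs $(\gamma,w)$ modulo $\Gamma$. Here $\gamma\colon\R\to S^\infty$ is a gradient line, and $w\colon\C\setminus\{0\}\to M$ is a Floer cylinder with input at $0$ and output at $\infty$. The almost complex structure on the circle $|z|=e^t$ depends on $\gamma(t)$, and we keep it close to a fixed one. All data are invariant under the shift of coordinates in $\C^\infty$, so the differential is $\F[u]$-linear. By monotonicity, each matrix entry of the maps we consider involves only finitely many powers of $u$.

Put $\QH_\Gamma=\QH\otimes H^*(B\Gamma)$. We use three further counts of pairs $(\gamma,w)$.
\begin{enumerate}
\item[(a)] Solutions on $\C\setminus\{0\}$, with Hamiltonian term pulled back under $z\mapsto z^p$, define continuation maps.
\item[(b)] Solutions on $\C$, with $w(0)$ constrained by a cohomology class of $M$, define the equivariant PSS isomorphism $\QH_\Gamma\to H(\cC(G))$; cf.\ \cite{Wi}.
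\item[(c)] Solutions on $\C\setminus\Gamma$, with the same constraint at $0$ and with an input from $C(G)$ at each point of $\Gamma$, define the equivariant product. Inserting the same cycle $v$ at all $p$ inputs gives a map $\cP_v\colon\QH_\Gamma\to H(\cC(G))$.
\end{enumerate}
With no constraint at $0$, the count in (c) is the map
\[
\cP\colon C^*(\Gamma;C(G)^{\otimes_\Lambda p})\to\cC(G)
\]
of Seidel and Shelukhin--Zhao. Up to an arbitrarily small error, it does not decrease the action. We need their theorem, in the filtered form used for monotone manifolds in \cite{Sh1}.

\begin{thm}[\cite{Se1,ShZ}]\label{Tate}
After $u$ is inverted, $\cP$ induces a quasi-isomorphism on the graded pieces of the action filtration. On these pieces only the tensors $y^{\otimes p}$ and the iterated orbits $y^p$ survive, and $\cP$ matches them up to a unit.
\end{thm}

\subsection{The connection on equivariant Floer homology}\label{conn}
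Let $Y\subset M$ be a cooriented submanifold of codimension two which is dual to $h$ and disjoint from the orbits under consideration. For a capped orbit $y$, let $I(y)$ be the intersection number of its capping with $Y$. Then $I(qy)=I(y)+1$ and $I(y^k)=kI(y)$.

To a solution $w$ of any of the above types we assign a zero-cycle $\dv(w)$ in $\C$. It consists of the points of $w^{-1}(Y)$, with signs, together with each input puncture, with multiplicity $I$ of that input. Its total multiplicity is $I$ of the output.

Let $\sigma\colon S^\infty\to\C$ be the sum of the coordinates. For $t\in\R$ put
\[
L_t=\{(0,z):|z|\leq e^t\}\cup\{(\lambda z,z):|z|=e^t,\ \lambda\geq0\}\subset\C^2 .
\]
This is a $\Gamma$-invariant, properly embedded, piecewise smooth plane. Orient it so that its first part has the complex orientation. Its second part then projects to the first coordinate preserving orientation. An \emph{incidence at time $t$} of a pair $(\gamma,w)$ is a point $z$ of $\dv(w)$, counted with its multiplicity, such that
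\[
\bigl(\sigma(\gamma(t)),z\bigr)\in L_t .
\]
This is a condition of codimension two.

Define $\nabla$ on $\cC(G)$ to be $\kappa q$ plus the count of parametrized cylinders with an incidence at time $0$. The count has two parts. In the first, $\sigma(\gamma(0))=0$, and the cylinder is weighted by the intersection number of its capped input half with $Y$. In the second, $w$ meets $Y$ at the point of the unit circle in the direction of $\sigma(\gamma(0))$. The operator $\nabla$ is $\F[u]$-linear, has degree two, and does not decrease the action.

The unweighted condition $\sigma(\gamma(0))=0$ represents the generator of $H^2(B\Gamma)$. So it defines an operator that is chain homotopic to $u$, by a homotopy that again counts Floer cylinders; cf.\ \cite{Se2}. It follows that on homology
\begin{equation}\label{Leibniz}
\nabla(qy)=q\nabla y+uqy .
\end{equation}
Modulo $u$ and $\xi$, the operator $\nabla$ is the cap product with $\tilde h$.

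\begin{prop}\label{horizontal}
The operator $\nabla$ is a chain map. The maps in \textup{(a)}, \textup{(b)} and \textup{(c)} commute with $\nabla$ up to homotopy, where $\QH_\Gamma$ carries the connection of Definition~\ref{hyper}. Each homotopy counts solutions of the same equation as the map itself.
\end{prop}

\begin{proof}
All maps are $\Lambda$-linear, so we can ignore the term $\kappa q$. Consider a one-dimensional space of solutions with an incidence. It is a weighted sum of oriented one-manifolds. One of them consists of solutions with a marked point $z\in w^{-1}(Y)$, and there is one more for each input puncture. Since $L_t$ has no boundary, the incidence condition creates no boundary points. Sphere bubbling has codimension two and does not occur.

Suppose that a trajectory from $y$ to $y'$ breaks off at an input puncture. The points of $w^{-1}(Y)$ that lie on this trajectory converge to the puncture, and their signed number is $I(y')-I(y)$. Together with the multiplicity $I(y)$, they give the multiplicity $I(y')$ that the puncture has on the remaining component. Hence these ends add up to the composition of our count with the differential. If a trajectory breaks off at the output while $t$ stays bounded, then the points on it tend to $\infty$ and cannot be incidences. For cylinders and $t=0$, this shows that $\nabla$ is a chain map.

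Now let $\Phi$ be one of the maps (a)--(c). Define a homotopy by counting its solutions with an incidence at an arbitrary time $t\in\R$. By the above, the ends with bounded $t$ give the commutator of this homotopy with the differentials. As $t\to+\infty$, a cylinder carrying the incidence breaks off at the output. The cycle $\dv$ of the other component converges to the input puncture of this cylinder, and its total multiplicity is $I$ of the orbit there. These ends give $\nabla\Phi$.

In case (a), the ends with $t\to-\infty$ give $\Phi\nabla$ in the same way. In cases (b) and (c), the origin is an interior point, constrained by a class $\alpha\in H^*(M;\F)$. As $t\to-\infty$, a marked point that maps to $Y$ collides with the origin from a prescribed direction. The limit has a sphere component, possibly constant, that carries the constraints $\alpha$ and $h$. Each such limit is glued in exactly one way, because the direction fixes the argument of the gluing parameter. These ends give $\Phi(h*\alpha)$. Thus $\nabla\Phi=\Phi\nabla$ on $H^*(M;\F)\otimes H^*(B\Gamma)$, and \eqref{Leibniz} extends this to all of $\QH_\Gamma$.
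\end{proof}

The \emph{$p$-curvature} of a connection is $\psi=\nabla^p-u^{p-1}\nabla$. It commutes with $u$, $q$ and $\nabla$. Let $\cQ\subset\QH_\Gamma$ be the $\F[u,q^{\pm1}]$-span of the powers of $h$. It has the basis $1,\nabla1,\dots,\nabla^n1$.

Set $u=1$, and write $\theta$ for $\nabla$ and $g(\theta)=\prod(\theta+\beta_i)$. Then $\theta q=q(\theta+1)$, and (Q1) reads $\theta^{n+1}1=cq\,g(\theta)1$. By induction on $j$,
\[
\prod_{i=0}^{j-1}(\theta-i)^{n+1}\,1=c^jq^j\prod_{i=0}^{j-1}g(\theta+i)\,1 .
\]
Taking $j=p$ and using homogeneity, we find that
\begin{equation}\label{pcurv}
\psi^s(\psi^N-cq^p)=0\quad\text{on }\cQ .
\end{equation}

\section{Proof of Theorem \ref{theorem}}\label{proof}

\subsection{Outline of the proof}
Assume that $\varphi$ has finitely many periodic points. The Floer complex of a high iterate is then filtered by finitely many values of the augmented action, which we call levels. We study the equivariant homology of each level of $\varphi^{pk}$, together with its connection, for $k\gg p\gg1$.

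Put $u=1$ and consider the vectors killed by a power of $\nabla$. Modulo $2Np$, the lowest action of such a vector is determined by $k$ times the mean index of a fixed point. Its highest degree is determined by the exponents of $M$ and does not depend on $k$. Since $e\QH$ is one-dimensional in each even degree, a dimension count produces vectors in the kernel of $\nabla$ that lie between a given action and a given degree.

If some mean index is irrational, we can place the action between two exponents. The resulting vector would split a Jordan block of the quantum connection. If all mean indices are rational, the count produces too many vectors. Both cases are impossible.

\subsection{The filtration by levels}
Let $H$ generate $\varphi$. For a capped fixed point $\bar x$ put
\[
\lambda_x=m(\bar x)/2N,\qquad \ell(x)=a(\bar x)-\lambda_x .
\]
The \emph{level} $\ell(x)$ does not depend on the capping. After replacing $\varphi$ by an iterate, we may assume the following:
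\begin{itemize}
\item every periodic point is fixed;
\item no linearized return map has a root of unity other than $1$ as an eigenvalue;
\item each $\lambda_x$ is either an integer or irrational.
\end{itemize}
Fix one capping for each $x$, with $\lambda_x=0$ whenever $\lambda_x$ is an integer. Choose $Y$ disjoint from the orbits of the fixed points.

We take $p$ large and congruent to $-1$ modulo the denominators of the $\beta_i$. We then take $k\geq k_0$, where $k_0$ is large depending on $p$. \emph{The notation $O(1)$ refers to bounds independent of both $p$ and $k$.} Call $x$ \emph{visible} if $\HF^{loc}(x)\neq0$, and put
\[
r_\ell=\sum_{\ell(x)=\ell}\dim\HF^{loc}(x).
\]
Then $r_\ell=O(1)$, since $r_\ell$ is at most the number of orbits of a fixed perturbation of $H$.

Let $G_k$ be a small perturbation of the $k$-th iterate of $H$ such that $G_k$ and $G_k^p$ are non-degenerate. Each generator $y$ of $C(G_k)$ is close to a unique capped orbit $q^j\bar x^k$, its \emph{parent}. We assign to $y$ the level of $x$, and the action and mean degree of its parent. Thus
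\begin{equation}\label{level}
a(y)=k\ell(y)+\frac{m(y)}{2N}=k\ell(y)+\frac{|y|}{2N}+O(1).
\end{equation}
The same applies to $G_k^p$, with $pk$ in place of $k$. The actions of the parents, and their $p$-fold sums, form discrete sets. Hence, for small perturbations, the differentials, the connection and the products do not decrease this rounded action.

The $k$-th and $(k+1)$-st iterates of $H$ differ by one period of the flow. So there are continuation maps between $G_k$ and $G_{k+1}$ in both directions that lower the action by at most $O(1)$. The same bound holds for the homotopies between their compositions and the identity. For the equivariant versions the bound is $p\cdot O(1)$.

\begin{lem}\label{levels}
For $k\geq k_0$, the differentials, the cap products, the connection, the above continuation maps and the associated homotopies do not decrease the level. If all inputs of an equivariant product, or of its homotopy, have level at least $\ell$, then so does the output. If in addition one input has level greater than $\ell$, then so does the output.
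\end{lem}

\begin{proof}
Let $y'$ occur in the image of $y$ under one of the maps in the first sentence. The Morse index on $S^\infty$ cannot decrease, so $|y'|\leq|y|+O(1)$. The action bounds and \eqref{level} now give $\ell(y')\geq\ell(y)-O(1)/k$. For a product with inputs $y_1,\dots,y_p$, we have $|y'|\leq\sum|y_i|+O(1)$ and $a(y')\geq\sum a(y_i)$. Hence
\[
\ell(y')\geq\frac1p\sum\ell(y_i)-\frac{O(1)}k .
\]
The claims follow because there are finitely many levels and $k\gg p$.
\end{proof}

Let $C_{\geq\ell}(k)\subset C(G_k)$ be the subcomplex spanned by the generators of level at least $\ell$, and let $C_\ell(k)$ be its quotient by the higher levels. Define $\cC_{\geq\ell}(k)$ and $\cC_\ell(k)$ in the same way from $\cC(G_k)$. We denote the homologies of these four complexes by
\[
V_{\geq\ell},\qquad V_\ell,\qquad \cV_{\geq\ell},\qquad \cV_\ell .
\]
By Lemma~\ref{levels} and Proposition~\ref{horizontal}, they do not depend on $k\geq k_0$. For the first two this holds as graded $\QH$-modules, and for the last two as graded modules with connection.

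\subsection{The Floer homology of a level}

\begin{prop}\label{structure}
The following statements hold for $k\geq k_0$.
\begin{enumerate}
\item[(i)] Multiplication by $u$ is injective on $\cV_{\geq\ell}$ and on $\cV_\ell$. The quotient $\cV_\ell/u\cV_\ell$ is an extension of $V_\ell$ by $\xi V_\ell$, and $\nabla$ acts on both by $\tilde h$.
\item[(ii)] The module $\cV_\ell$ has a homogeneous basis over $\F[u]$ with $2\dim\HF^{loc}(x)$ elements for each parent $q^j\bar x^{pk}$ of level $\ell$. Half of these have even degree. If $y$ is one of them and $m$ is the mean degree of the parent, then $m\leq|y|\leq m+2n+1$, and $\nabla y-juy$ is a combination of basis elements whose parents have mean degree greater than $m$.
\item[(iii)] The identity $\psi^s(\psi^N-cq^p)=0$ holds on $\cV_\ell$.
\item[(iv)] There is exactly one level $\ell_*$ with $eV_{\ell_*}\neq0$, and $eV_{\ell_*}\cong e\QH$.
\end{enumerate}
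\end{prop}

\begin{proof}
Let $C$ be $C_{\geq\ell}(k)$ or $C_\ell(k)$, and let $\cC$ be the corresponding equivariant complex. By Lemma~\ref{levels}, $\cP$ induces a map $C^*(\Gamma;C^{\otimes p})\to\cC$. By Theorem~\ref{Tate}, after inverting $u$ this map is a quasi-isomorphism in every bounded action window. Hence it is a quasi-isomorphism after completion in $q$, and therefore also over the fraction field of $\F[u,q^{\pm1}]$.

To compute its source, split the filtered complex $C$ into single generators and acyclic pairs $y\to y'$; see \cite{UZ}. Free $\Gamma$-orbits of tensors do not contribute once $u$ is inverted. What remains is spanned over $\Lambda$ by the $p$-th tensor powers of the generators, and each acyclic pair remains acyclic. Thus we obtain the complex $\bigoplus_{j=0}^{p-1}q^jC$, with the actions in $C$ multiplied by $p$, tensored with $\F[u^{\pm1}]\otimes\langle1,\xi\rangle$. This has two consequences.

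First, $H(\cC)$ has rank $2\rk_\Lambda H(C)$ over $\F[u,q^{\pm1}]$, and the classes $\cP_v(1)$ and $\cP_v(\xi)$ span it up to torsion. Second, for every bounded action window $J$,
\begin{equation}\label{Smith}
\dim H\bigl(C_\ell(pk)^J\bigr)\ \geq\ \sum_{j=0}^{p-1}\dim H\bigl(C_\ell(k)^{(J-j)/p}\bigr).
\end{equation}
Indeed, the rank over $\F[u]$ of the equivariant homology in the window $J$ is at most twice the left side, and it equals twice the right side.

(i) The complex $\cC/u\cC$ is an extension of two copies of the non-equivariant complex for the iterate $pk$. The homology of that complex is isomorphic to $H(C)$. So $H(\cC/u\cC)$ has rank at most $2\rk H(C)$ over $\Lambda$. Now consider the exact sequence
\[
0\to H(\cC)/uH(\cC)\to H(\cC/u\cC)\to\ker u\to0 .
\]
Its first term already has rank at least $2\rk H(C)$. Hence $\ker u=0$, and the connecting map between the two copies vanishes.

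(ii) Call a window \emph{full} if the dimension of the homology of the level complex in it equals the sum of the local dimensions. It is never larger than that sum. All sufficiently short windows are full for a given $k$. Recall that the local dimensions do not change under iteration. So \eqref{Smith} shows that if all windows shorter than $L$ are full for $k$, then all windows shorter than $pL$ are full for $pk$.

On the other hand, by \eqref{level}, two generators of the same level and of adjacent degrees differ in action by $O(1)$. Hence the action spectral sequence of $C_\ell(p^ik)$ degenerates for large $i$. Therefore $\rk V_\ell=r_\ell$, and $\cV_\ell$ has rank $2r_\ell$.

The first page of the action spectral sequence of $\cC_\ell(k)$ is the sum of the local equivariant homologies of the parents. The argument in (i) shows that each of these has rank at most $2\dim\HF^{loc}(x)$ over $\F[u]$. In the case of equality it is free, and modulo $u$ it is an extension of $\HF^{loc}(x^{pk})$ by $\xi\HF^{loc}(x^{pk})$. Since $\cV_\ell$ has rank $2r_\ell$, equality holds for every parent and the spectral sequence degenerates. Lift bases of the local groups to $\cV_\ell$. The lifts form a basis, because the action is bounded above in each degree.

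Within a level, the orders by action and by mean degree agree. It remains to compute $\nabla$ on a local group. The cylinders involved stay near the orbit of $x$, so they miss $Y$. Hence $\dv(w)$ is the origin, with multiplicity
\[
I(q^j\bar x^{pk})=j+pkI(\bar x)\equiv j\pmod p .
\]
The term $\kappa q$ raises the action. So $\nabla$ acts on the local group by $ju$.

(iii) The maps $\cP_v\colon\QH_\Gamma\to\cV_\ell$ commute with $\nabla$, by Proposition~\ref{horizontal} and Lemma~\ref{levels}. By \eqref{pcurv}, the identity holds on the classes $\cP_v(1)$ and $\cP_v(\xi)$. These span the free module $\cV_\ell$ up to torsion.

(iv) In any three consecutive degrees, $C_{\geq\ell}(k)$ is an action superlevel set. By \eqref{level}, the gap in action below it grows linearly with $k$. So Lemma~\ref{field} shows that $eV_{\geq\ell}\to e\QH$ is injective. Hence the modules $eV_\ell$ are the graded pieces of a filtration of $e\QH$ by graded ideals. As $e\QH$ is a graded field, exactly one piece is non-zero.
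\end{proof}

\subsection{Connections in positive characteristic}\label{algebra}
Let $\cV$ be one of the modules $\cV_\ell$, $\cV_{\geq\ell}$ or $\cQ$. Then $u$ is injective on $\cV$, and $\cV/u\cV$ has rank $O(1)$ over $\Lambda$. Let $R=O(1)$ be twice an integer upper bound for these ranks. By Proposition~\ref{structure}(iii) and the long exact sequences of the level filtration, a power of $\psi(\psi^N-cq^p)$ annihilates $\cV$. The operator $\psi^N/cq^p$ has degree zero, so its generalized eigenspaces give a splitting of graded modules with connection
\[
\cV=\cV^0\oplus\cV^1 .
\]
Here $\psi$ is nilpotent on $\cV^0$ and invertible on $\cV^1$.

Fix a parity, and let all degrees in this subsection have that parity. Let $W_d$ be the part of $\cV$ of degree $d$. We regard $u\colon W_d\to W_{d+2}$ as an inclusion and let $W$ be the union. As before, we write $\theta$ for the operator induced by $\nabla$. Then
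\[
qW_d=W_{d+2N},\qquad \theta W_d\subset W_{d+2},\qquad \theta q=q(\theta+1),
\]
and $W_d=W^0_d\oplus W^1_d$.

Let $T\subset W^0$ be the generalized kernel of $\theta$. Since $\psi=\theta^p-\theta$, the space $W$ is the direct sum of $T$ and a canonical complement on which $\theta$ is invertible. Put
\[
S_d=\sum_{i\geq0}\theta^iW^0_d,\qquad T_d=T\cap S_d,\qquad \Pi=2Np .
\]
Both $S_d$ and $T_d$ are preserved by $\theta$, and $q^pT_d=T_{d+\Pi}$. We call $d$ a \emph{jump} of $\cV$ if $T_d\neq T_{d-2}$, and we count it with multiplicity $\dim T_d/T_{d-2}$.

\begin{lem}\label{jumps}
The filtrations have the following properties.
\begin{enumerate}
\item[(i)] $W_d^0\subset S_d\subset W^0_{d+R}$.
\item[(ii)] The number of jumps in a period of length $\Pi$ is $\rho=\dim W^0_d/W^0_{d-2N}$.
\item[(iii)] If $T_{d-R}=T_d$, then the projection to $T$ restricts to an idempotent of $W_d$ with image $T_d$.
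\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the lemma of G\'erard and Levelt \cite{GL}; we include the argument. Since $\theta$ satisfies a polynomial equation on $W^0$, the space $S_d$ lies in $W^0_{d'}$ for some $d'$. Thus $W^0_d$ has finite codimension in $S_d$. As $S_{d-2N}=q^{-1}S_d$, it follows that $\dim S_d/S_{d-2N}=\rho\leq R/2$. This quotient is generated under $\theta$ by the image of $W_d^0$, and the powers $\theta^i$ with $i<\rho$ suffice. Hence $S_d\subset W^0_{d+R}+S_{d-2N}$. Iterating this inclusion proves (i).

For (ii), filter $S_d/S_{d-\Pi}$ with the $p$ quotients $q^{-j}(S_d/S_{d-2N})$, $0\leq j<p$. All eigenvalues of $\theta$ lie in $\F_p$, and $q^{-j}$ shifts them by $-j$. So zero occurs exactly $\rho$ times.

For (iii), the projection $W^0\to T$ is a polynomial in $\theta$, so it maps $W^0_d$ into $T_d$. By (i), $T_d=T_{d-R}\subset W_d$.
\end{proof}

For $\cQ$ the jumps can be computed. By our choice of $p$, the number $j_i=(p+1)\beta_i$ is an integer between $2$ and $p-1$, and it is congruent to $\beta_i$ modulo $p$.

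\begin{lem}\label{Jordan}
For $\cV=\cQ$ and even degrees, $T_\Pi/T_0\cong\F[\theta]/\theta^s$. The jumps in $(0,\Pi]$ are the numbers $2Nj_i=\beta_i\Pi+O(1)$.
\end{lem}

\begin{proof}
Let $\varepsilon_j$ be the projection of $q^j1$ to $T$. The space $W_d$ is spanned by the vectors $\theta^iq^j1$ with $2i+2Nj\leq d$. So $T_d$ is generated under $\theta$ by the $\varepsilon_j$ with $2Nj\leq d$. Multiplying (Q1) by $q^j$ gives
\[
(\theta-j)^{n+1}\varepsilon_j=c\,g(\theta-j-1)\,\varepsilon_{j+1}.
\]
For $0<j<p$, the operator $\theta-j$ is invertible on $T$. The operator $g(\theta-j-1)$ is an invertible one times a power of $\theta$, whose exponent is the number of $i$ with $j_i=j+1$. Hence, for $1\leq j\leq p$,
\[
\F[\theta]\varepsilon_j=\theta^{\#\{i\,:\,j_i>j\}}\,\F[\theta]\varepsilon_p .
\]
So $T_\Pi/T_0$ is generated by $\varepsilon_p$. Its dimension is $s$ by Lemma~\ref{jumps}(ii), and both claims follow.
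\end{proof}

Now let $\cV=\cV_\ell$. Put $\delta=1$ if $\ell=\ell_*$ and $\delta=0$ otherwise. By Proposition~\ref{structure}(i) and (iv), we have $\dim W^1_{d+2}/W^1_d=\delta$ for all $d$. Therefore, in each parity,
\begin{equation}\label{total}
\cV_\ell\text{ has exactly }r_\ell-\delta N\text{ jumps per period.}
\end{equation}
Proposition~\ref{structure}(ii) gives a basis of $W$ over $\F$ in which $\theta$ is triangular, and $W_d$ is spanned by the basis elements of degree at most $d$. Let $U_m$ be the span of the basis elements whose parents have mean degree at least $m$. Then $\theta U_m\subset U_m$. By Lemma~\ref{jumps}(i),
\begin{equation}\label{disjoint}
U_m\cap T_d=0\quad\text{if }d<m-R .
\end{equation}
Unlike $T_d$, the space $U_m$ depends on $k$. The next lemma is the dimension count mentioned in the outline.

\begin{lem}\label{count}
If $m+2n+2\leq d'\leq d$, then
\[
\dim(U_m\cap T_d\cap\ker\theta)\ \geq\
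\dim\coker\bigl(\theta|_{U_m/U_{m+1}}\bigr)+\dim\coker\bigl(\theta|_{T_d/T_{d'}}\bigr)-\delta .
\]
\end{lem}

\begin{proof}
Consider the finite-dimensional spaces
\[
X=U_m\cap(S_d\oplus W^1_d),\qquad X^+=U_m\cap(S_d\oplus W^1_{d+2}).
\]
Then $\theta$ maps $X$ to $X^+$, with kernel $U_m\cap T_d\cap\ker\theta$, and $\dim X^+\leq\dim X+\delta$. So it suffices to bound the cokernel from below.

Using the projection to $W^0$ in the second factor, we obtain a map
\[
X^+\to U_m/U_{m+1}\ \oplus\ S_d/S_{d'} .
\]
We claim that it is surjective. Every basis element outside $U_{m+1}$ lies in $W_{d'}$, so its projection to $W^0$ lies in $S_{d'}$. Those that belong to $U_m$ therefore lie in $X^+$ and map onto the first summand. Given $y\in S_d$, remove from $y$ its components outside $U_{m+1}$. The result lies in $X^+$ and maps to $(0,[y])$. This proves the claim.

The map intertwines $\theta$. Hence $X^+/\theta X$ surjects onto the sum of the cokernels of $\theta$ on the two summands. Finally, $\theta$ has the same cokernel on $S_d/S_{d'}$ as on $T_d/T_{d'}$.
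\end{proof}

\begin{lem}\label{rational}
Assume that $\lambda_x=0$ for every visible $x$ of level $\ell$. Then, in each parity, $\cV_\ell$ has at least $r_\ell-\delta$ jumps within $O(1)$ of zero.
\end{lem}

\begin{proof}
The parent $q^j\bar x^{pk}$ has mean degree $2Nj$. So $U_0/U_1$ has dimension $r_\ell$, and $\theta$ vanishes on it by Proposition~\ref{structure}(ii). Apply Lemma~\ref{count} with $m=0$ and $d=d'\in\{2n+2,2n+3\}$, and use \eqref{disjoint}.
\end{proof}

\subsection{Comparison with the quantum connection}
We complete the proof in four steps.

\smallskip\noindent
\emph{Step 1. If $\ell\neq\ell_*$, then all jumps of $\cV_\ell$ lie within $O(1)$ of $\Pi\Z$.}

Let $x$ be visible and of level $\ell$. The parent $\bar x^{pk}$ has mean degree $m=k\lambda_x\Pi$, and it has $j=0$. So $\theta$ has a non-zero cokernel on $U_m/U_{m+1}$. Since $\delta=0$, Lemma~\ref{count} with $d=d'$ and \eqref{disjoint} give a jump within $O(1)$ of $k\lambda_x\Pi$.

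The jumps do not depend on $k$, and there are $O(1)$ of them per period. Hence the points $k\lambda_x$, $k\geq k_0$, lie in a closed subset of $\R/\Z$ of measure $O(1)/p$. As $p$ is large, $\lambda_x$ cannot be irrational. So $\lambda_x=0$. Lemma~\ref{rational} and \eqref{total} now account for all jumps, in both parities.

\smallskip\noindent
\emph{Step 2. Away from $\Pi\Z$, the module $\cV_{\ell_*}$ has the same jumps and the same Jordan block as $\cQ$.}

Call an even number $d$ \emph{good} if it is at distance greater than $R+5$ from every jump, of either parity, of all the modules $\cV_\ell$ and $\cV_{\geq\ell}$. By Lemma~\ref{jumps}(ii), every real number is within $O(1)$ of a good one.

Let $d'<d$ be good, and consider the long exact sequences
\[
\cdots\to\cV_{>\ell}\to\cV_{\geq\ell}\to\cV_\ell\to\cdots .
\]
Their maps commute with $u$, $q$ and $\nabla$. By Lemma~\ref{jumps}(iii), the spaces $T_{d+i}$ with $|i|\leq3$ are natural direct summands of the terms of degree $d+i$. So they form exact sequences in this range, and the same holds for $d'$. Consequently, the quotients $T_{d+i}/T_{d'+i}$ form exact sequences for $|i|\leq1$.

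Suppose further that $[d',d]\subset[A,\Pi-A]$, where $A=O(1)$ is sufficiently large. By Step~1, these quotients vanish for every $\cV_\ell$ with $\ell\neq\ell_*$. By induction on the levels, they vanish for $\cV_{>\ell_*}$, and both maps
\[
\cV_{\ell_*}\longleftarrow\cV_{\geq\ell_*}\longrightarrow H(\cC(G_k))\cong\QH_\Gamma
\]
induce isomorphisms on $T_d/T_{d'}$. The last identification respects the connections by Proposition~\ref{horizontal}.

By (Q2), the even part of $\QH_\Gamma$ is the sum of $\cQ$ and a module that is freely generated by classes of degree $O(1)$ killed by $\nabla$. The jumps of the second summand lie within $O(1)$ of $\Pi\Z$. We conclude that
\begin{equation}\label{compare}
(T_d/T_{d'})(\cV_{\ell_*})\cong(T_d/T_{d'})(\cQ)
\end{equation}
as $\F[\theta]$-modules, for all good $d'<d$ in $[A,\Pi-A]$.

From now on $W$ refers to the even part of $\cV_{\ell_*}$. Fix good numbers $d_0$ and $d_3$ in $[A,\Pi-A]$ with $d_0=O(1)$ and $\Pi-d_3=O(1)$. By \eqref{compare} and Lemma~\ref{Jordan},
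\begin{equation}\label{block}
T_{d_3}/T_{d_0}\cong\F[\theta]/\theta^s .
\end{equation}

\smallskip\noindent
\emph{Step 3. Every visible $x$ of level $\ell_*$ has $\lambda_x=0$.}

Suppose that $\lambda_x$ is irrational. Let $\beta_-<\beta_+$ be two distinct exponents. Choose $k\geq k_0$ and $i\in\Z$ such that $k\lambda_x+i$ lies in the middle third of $(\beta_-,\beta_+)$. The parent $q^{pi}\bar x^{pk}$ has mean degree $m=(k\lambda_x+i)\Pi$, and its eigenvalue is $pi=0$ in $\F$. So $\theta$ has a non-zero cokernel on $U_m/U_{m+1}$.

Choose good numbers $d_1<m-R$ and $d_2\geq m+2n+2$, both within $O(1)$ of $m$. Since $p$ is large, $\cQ$ has a jump between $d_0$ and $d_1$, and another between $d_2$ and $d_3$. By \eqref{compare},
\[
T_{d_1}/T_{d_0}\neq0\qquad\text{and}\qquad T_{d_3}/T_{d_2}\neq0 .
\]
The operator $\theta$ is nilpotent on the second space, so its cokernel there is non-zero. Lemma~\ref{count}, with $\delta=1$, now gives a vector
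\[
0\neq y\in U_m\cap T_{d_3},\qquad \theta y=0 .
\]
In the module \eqref{block}, every non-zero submodule contains the kernel of $\theta$. Applying this to $T_{d_1}/T_{d_0}$, we find that $y\in T_{d_1}$. This contradicts \eqref{disjoint}.

\smallskip\noindent
\emph{Step 4. Counting the jumps.}

By Step~3 and Lemma~\ref{rational}, the even part of $\cV_{\ell_*}$ has at least $r_{\ell_*}-1$ jumps within $O(1)$ of zero. By \eqref{compare} and Lemma~\ref{Jordan}, it has $s$ further jumps, within $O(1)$ of the points $\beta_i\Pi$. Comparing with \eqref{total}, we obtain
\[
r_{\ell_*}-1+s\ \leq\ r_{\ell_*}-N .
\]
This is impossible, since $s+N=n+1\geq2$. Hence $\varphi$ has infinitely many periodic points, and Theorem~\ref{theorem} is proved. \qed

\end{document}
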